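\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\title{A Weyl Law for the Yang--Mills Functional}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\YM}{\operatorname{YM}}
\newcommand{\Map}{\operatorname{Map}_*}
\newcommand{\step}[2]{\medskip\noindent\emph{\underline{Step #1}} (#2)}

\begin{document}
\maketitle
\begin{abstract}
We show that the homological dimension of a sublevel set of the Yang--Mills functional on a closed oriented Riemannian four-manifold is at most linear in the energy. For the group $SU(2)$, we deduce a two-term Weyl law for the mod $2$ min-max values, with coefficients independent of the manifold, the metric and the bundle.
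\end{abstract}
\tableofcontents

\section{Introduction}
Let $(X,g)$ be a closed, connected, oriented Riemannian four-manifold, let $G$ be a compact connected Lie group with a bi-invariant metric and let $P\to X$ be a principal $G$-bundle. The Yang--Mills energy of a connection $A$ on $P$ is
\begin{align}
\YM(A)=\int_X|F_A|^2.
\end{align}
Gromov \cite{Gro88} proposed to regard the levels at which homology classes enter the sublevel sets of an energy as its spectrum, and raised the problem of finding analogues of Weyl's law for such spectra. For the length functional on the loop space of a closed simply connected manifold, the level of a class is comparable to its degree \cite{Gro78}. For the volume of cycles, growth rates were obtained by Gromov and Guth \cite{Guth} and a Weyl law by Liokumovich--Marques--Neves \cite{LMN}. The Allen--Cahn energy is treated in \cite{GG}.

In dimension four, $\YM$ is conformally invariant and the Palais--Smale condition fails because of bubbling. Taubes \cite{Tau88,Tau89} developed a Morse theory which accounts for this failure but, as far as we know, the growth of the spectrum has not been determined on any four-manifold. We determine it here for $G=SU(2)$ and coefficients in $\bF_2$.

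\subsection{Setup}
Let $\cA$ be the affine space of $W^{2,2}$ connections on $P$, let $\cG$ be the group of $W^{3,2}$ gauge transformations and let $\cG_0\subset\cG$ consist of those which are the identity over a base point of $X$. The quotient $\cB=\cA/\cG_0$ is a Hilbert manifold, $\cA\to\cB$ is a principal bundle, and there is a weak homotopy equivalence
\begin{align}\label{classify}
\cB\simeq\Map(X,BG)_P
\end{align}
with the component of the space of based maps which classifies $P$ \cite[\S5.1]{DK}. Put $\cB^{<E}=\{[A]\in\cB:\YM(A)<E\}$. Homology has coefficients in $\bF_2$ unless indicated otherwise.

\begin{definition}
The \textbf{\emph{width}} of a nonzero class in $H_*(\cB)$ is the infimum of those $E$ for which it comes from $H_*(\cB^{<E})$. The \textbf{\emph{counting function}} and the \textbf{\emph{$k$-th min-max value}} of $\YM$ are
\begin{align}
N(E)=\operatorname{rank}\big(H_*(\cB^{<E})\to H_*(\cB)\big),\qquad
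\omega_k=\inf\{E:N(E)\ge k\}.
\end{align}
\end{definition}

\subsection{Main result}
The following theorem is proved in \S\ref{last}.

\begin{theorem}\label{main}
Let $X,g,G,P$ be as above.
\begin{enumerate}[\normalfont(i)]
\item There is a constant $C=C(X,g,G)$ such that, for every $E>0$ and every abelian group $\Lambda$,
\begin{align}
H_q(\cB^{<E};\Lambda)=0\quad\text{for all }q>C(1+E).
\end{align}
\item Suppose $G=SU(2)$ and write $T=\log_2E$. Then, as $E\to\infty$,
\begin{align}\label{weyl}
\log_2N(E)=\tfrac16T^3-T^2\log_2T+O(T^2).
\end{align}
Consequently, there is a constant $C'=C'(X,g,P)$ such that for all large $k$,
\begin{align}\label{values}
\frac1{C'}\le\frac{\omega_k}{(\log_2k)^{2/3}\cdot2^{(6\log_2k)^{1/3}}}\le C'.
\end{align}
\end{enumerate}
\end{theorem}

\begin{remark}
By (i), a nonzero class of degree $q$ has width at least $q/C-1$. If $X=S^4$ and $G=SU(2)$, Lemma \ref{cheap} gives a linear upper bound for the width of every class. Thus Gromov's theorem on loop spaces has an exact counterpart in this case, and the linear order in (i) is optimal. We do not determine whether the ratio in \eqref{values} converges, and we do not treat other groups or coefficients in (ii).
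\end{remark}

\begin{remark}
The earlier result closest to (i) is due to Gursky--Kelleher--Streets \cite{GKS}. Using a Cwikel--Lieb--Rozenblum inequality, they bound the index of a Yang--Mills connection linearly in its energy when the Yamabe constant is positive. A bound at critical points does not control the topology created by bubbling. We therefore regularize the functional, in the spirit of \cite{SU}, and bound the index of the regularization uniformly. This works because the regularizing term enters through its logarithm. The passage from index to homology is as in \cite{MP,LS}.
\end{remark}

\begin{remark}
The cycles in (ii) consist of bubbles nested along trees. Configurations of instantons, and their detection by a $K$-theoretic index, go back to Atiyah--Jones \cite{AJ}. Homology operations were introduced into the subject by Boyer--Mann \cite{BM}, and the cohomology of $\cB$ for simply connected $X$ was studied by Masbaum \cite{Mas}. What we need to add is that almost all of these cycles stay independent on an arbitrary $X$, spin or not (Proposition \ref{independent}).
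\end{remark}

\section{Preparation}
\subsection{Notation}
In this section, \S\ref{sublevel} and Appendix \ref{app-est}, the letter $C$ denotes constants depending only on $X,g,G$. In particular, they never depend on a connection. We write $\|\cdot\|$ for the $L^2$ norm and, for a tensor $a$ with values in $\operatorname{ad}P$, we put $\|a\|_{k,A}^2=\sum_{j\le k}\|\nabla_A^ja\|^2$. The Kato and Sobolev inequalities give
\begin{align}\label{sobolev}
\|a\|_{L^4}\le C\|a\|_{1,A},\qquad
\|a\|_{L^8}+\|\nabla_Aa\|_{L^4}\le C\|a\|_{2,A}.
\end{align}
Let $\Omega^1$ be the space of $W^{2,2}$ one-forms with values in $\operatorname{ad}P$. For each $A\in\cA$, we have a splitting into closed subspaces \cite[\S4.2]{DK}
\begin{align}\label{hodge}
\Omega^1=\ker d_A^*\oplus d_A(\operatorname{Lie}\cG).
\end{align}
Define $\Phi(A)=\nabla_AF_A$ and $V(A)=\|\Phi(A)\|^2$. From $F_{A+a}=F_A+d_Aa+\frac12[a\wedge a]$ we get
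\begin{align}\label{expand}
\Phi(A+a)=\Phi(A)+L_Aa+\Phi_2(a)+\Phi_3(a),\qquad
L_Aa=\nabla_Ad_Aa+[a\otimes F_A],
\end{align}
where $\Phi_j$ is homogeneous of degree $j$ and, pointwise,
\begin{align}\label{remainders}
|\Phi_2(a)|\le C|a||\nabla_Aa|,\qquad|\Phi_3(a)|\le C|a|^3.
\end{align}
Thus $\YM$ and $V$ are smooth $\cG$-invariant functions on $\cA$. By \eqref{sobolev},
\begin{align}\label{FL4}
\|F_A\|_{L^4}^2\le C(\YM(A)+V(A)).
\end{align}

\subsection{\emph{A priori} estimates}
The proofs of the next three lemmas are in Appendix \ref{app-est}.

\begin{lemma}[Absorbing the curvature]\label{absorb}
For each $\theta>0$ there is a constant $C_\theta=C_\theta(X,g,G)$ with the following property. For every $A\in\cA$, there is a closed subspace $W\subset\Omega^1$ of codimension at most $C_\theta(1+\YM(A))$ such that
\begin{align}
\int_X(1+|F_A|)|a|^2\le\theta\|\nabla_Aa\|^2\quad\text{for all }a\in W.
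\end{align}
\end{lemma}

\begin{lemma}[Elliptic estimate]\label{elliptic}
If $A\in\cA$, $a\in\Omega^1$ and $d_A^*a=0$, then
\begin{align}
\|a\|_{2,A}\le C\|L_Aa\|+C(1+\|F_A\|_{L^4})\|a\|_{1,A}.
\end{align}
\end{lemma}

\begin{lemma}[Weak compactness]\label{weak}
A sequence in $\cA$ on which $\YM+V$ is bounded has a subsequence which is $\cG$-equivalent to a sequence bounded in $W^{2,2}$.
\end{lemma}

\section{Morse theory for a regularized energy}\label{sublevel}
For $\delta>0$, we study the function on $\cB$ given by
\begin{align}
f_\delta=\YM+\delta\log(1+V).
\end{align}

\subsection{Compactness}
The norms $\|\cdot\|_{2,A}$ form a $\cG$-invariant Riemannian metric on $\cA$. We give $\cB$ the quotient metric.

\begin{lemma}\label{complete}
The Riemannian manifold $\cB$ is complete.
\end{lemma}
\begin{proof}
Expanding $\nabla_{A+b}$ and using \eqref{sobolev}, we find
\begin{align}
\big|\|a\|_{2,A+b}-\|a\|_{2,A}\big|\le C\big(\|b\|_{2,A}+\|b\|_{2,A}^2\big)\|a\|_{2,A}.
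\end{align}
So there is $r>0$, independent of $A$, such that on the ball $\{A+b:\|b\|_{2,A}\le r\}$ the metric agrees with the fixed Hilbert norm $\|\cdot\|_{2,A}$ up to a factor $2$. Hence $\cA$ is complete. A path of finite length in $\cB$ has a horizontal lift of the same length, and therefore has a limit.
\end{proof}

\begin{lemma}\label{PS}
For each $\delta>0$, the function $f_\delta$ satisfies the Palais--Smale condition on $\cB$.
\end{lemma}
\begin{proof}
Suppose $f_\delta(A_i)$ is bounded and $df_\delta(A_i)\to0$. The compact group $\cG/\cG_0$ acts continuously on $\cB$, so it suffices to find a subsequence converging modulo $\cG$. By Lemma \ref{weak}, we may assume $A_i=A+b_i$ with $b_i\rightharpoonup0$ in $W^{2,2}$. Write $b_i=c_i+d_A\xi_i$ according to \eqref{hodge}, with $\xi_i$ orthogonal to $\ker d_A$. Then $c_i\rightharpoonup0$ in $W^{2,2}$ and $\xi_i\rightharpoonup0$ in $W^{3,2}$.

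A weakly null sequence in $W^{3,2}$ tends to zero in $C^0\cap W^{1,4}\cap W^{2,3}$. Its product with a bounded sequence in $W^{2,2}$ therefore tends to zero in $W^{2,2}$. It follows that, after applying the gauge transformations $\exp\xi_i$, we have
\begin{align}
A_i=A+a_i,\qquad a_i-c_i\to0\text{ in }W^{2,2}.
\end{align}
In particular, $a_i\rightharpoonup0$ in $W^{2,2}$ and $a_i\to0$ in $W^{1,2}\cap L^6$.

Both $df_\delta(A_i)a_i$ and $d\YM(A_i)a_i$ tend to zero. Since $V(A_i)$ is bounded, we get $dV(A_i)a_i\to0$. On the other hand, $L_Aa_i\rightharpoonup0$ in $L^2$, while $\Phi_2(a_i)$ and $\Phi_3(a_i)$ tend to zero in $L^2$ by \eqref{remainders}. So \eqref{expand} gives
\begin{align}
dV(A_i)a_i=2\langle\Phi(A)+L_Aa_i,L_Aa_i\rangle+o(1)=2\|L_Aa_i\|^2+o(1).
\end{align}
Thus $L_Aa_i\to0$, and hence $L_Ac_i\to0$, in $L^2$. Lemma \ref{elliptic} now shows that $c_i\to0$ in $W^{2,2}$, so $A_i\to A$.
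\end{proof}

\subsection{A uniform index bound}
A quadratic form is \emph{coercive} on a subspace if it is bounded below there by a positive multiple of the squared norm.

\begin{proposition}\label{index}
There are constants $C_0,C_1>0$, depending only on $X,g,G$, such that the following holds whenever $E>0$ and $0<2C_1(1+E)\delta\le1$. At every critical point of $f_\delta$ with $f_\delta\le E$, the Hessian is coercive on a closed subspace of the tangent space to $\cB$ of codimension at most $C_0(1+E)$.
\end{proposition}
\begin{proof}
Let $A$ represent the critical point, so that $\YM(A)\le E$. For $a\in\ker d_A^*$, primes will denote derivatives at $t=0$ along the line $A+ta$.

\step{1}{The Yang--Mills term}
The Weitzenb\"ock formula gives
\begin{align}
\YM''=2\|d_Aa\|^2+2\langle F_A,[a\wedge a]\rangle
\ge2\|\nabla_Aa\|^2-C\int_X(1+|F_A|)|a|^2.
\end{align}
Apply Lemma \ref{absorb} with $\theta=(C+1)^{-1}$. On $W\cap\ker d_A^*$, we then have
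\begin{align}\label{YM2}
\YM''\ge\|a\|_{1,A}^2.
\end{align}

\step{2}{The regularizing term}
Write $V=V(A)$ and $m^2=(1+E)(1+V)$. By Lemma \ref{elliptic} and \eqref{FL4},
\begin{align}\label{ell2}
\|a\|_{2,A}\le C\|L_Aa\|+Cm\|a\|_{1,A}.
\end{align}
From \eqref{sobolev}, \eqref{expand} and \eqref{remainders}, we obtain
\begin{align}
V''=2\|L_Aa\|^2+4\langle\Phi(A),\Phi_2(a)\rangle
\ge2\|L_Aa\|^2-C\sqrt V\,\|a\|_{1,A}\|a\|_{2,A}.
\end{align}
Insert \eqref{ell2} and use $\sqrt V\le m$ and Young's inequality. For a suitable $C_1$, this gives
\begin{align}\label{V2}
V''\ge\|L_Aa\|^2-C_1(1+E)(1+V)\|a\|_{1,A}^2.
\end{align}

\step{3}{Conclusion}
We have
\begin{align}
f_\delta''=\YM''+\frac{\delta V''}{1+V}-\frac{\delta(V')^2}{(1+V)^2}.
\end{align}
The factor $1+V$ in \eqref{V2}, for which we have no bound uniform in $\delta$, cancels against the denominator. On $W'=W\cap\ker d_A^*\cap\ker dV(A)$, the estimates \eqref{YM2} and \eqref{V2} yield
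\begin{align}
f_\delta''\ge\frac12\|a\|_{1,A}^2+\frac\delta{1+V}\|L_Aa\|^2,
\end{align}
which is coercive by \eqref{ell2}. The tangent space to $\cB$ is $\Omega^1/d_A(\operatorname{Lie}\cG_0)$. By \eqref{hodge}, $\ker d_A^*$ embeds in it as a closed subspace of codimension at most $\dim G$. So the image of $W'$ is closed and has codimension at most $C_\theta(1+E)+1+\dim G$. Since $A$ is critical, the Hessian on $\cB$ pulls back to $f_\delta''$.
\end{proof}

\section{Homology classes carried by bubbles}\label{bubbles}
In this section $G=SU(2)=Sp(1)$, so that $\Omega^jBG\simeq\Omega^{j-1}S^3$. Up to homotopy, $X$ is a CW complex with one $0$-cell and one $4$-cell. Let $Y$ be its $3$-skeleton and $\alpha:S^3\to Y$ the attaching map of the $4$-cell. The degree one collapse $X\to S^4$ induces
\begin{align}
\iota:\Omega^4BG\to\Map(X,BG).
\end{align}
This is a bijection on components, as bundles on $X$ and on $S^4$ are classified by $c_2\in\bZ$. Let $\Omega^4_\kappa BG$ be the component corresponding to $P$. Using \eqref{classify}, we get a map $\iota_*:H_*(\Omega^4_\kappa BG)\to H_*(\cB)$.

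\begin{definition}\label{triangular}
A graded polynomial algebra over $\bF_2$ is \textbf{\emph{triangular}} if its generators can be divided into groups indexed by $\ell\ge1$ so that the $\ell$-th group has $\ell+O(1)$ elements, all with degrees in $[2^{\ell-1},2^{\ell+1}]$.
\end{definition}

We will bound $H_*(\cB)$ from above, and the image of $\iota_*$ from below, by triangular algebras.

\subsection{Loop spaces}
We write $*$ for the Pontryagin product, $[n]$ for the class of a point in the $n$-th component and $Q_i:H_d\to H_{2d+i}$ for the Dyer--Lashof operations. We use the following classical computations \cite[Part III, \S3]{CLM}. The algebra $H_*(\Omega S^3)$ is polynomial on a class of degree $2$. The algebra $H_*(\Omega^2S^3)$ is polynomial on the classes $y_\ell=Q_1^{\ell-1}y_1$ of degree $2^\ell-1$, for $\ell\ge1$. Finally, $H_*(\Omega^4_0BG)=H_*(\Omega^3_0S^3)$ is polynomial on
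\begin{align}\label{generators}
x_{a,b}=(Q_1^aQ_2^b[1])*[-2^{a+b}],\qquad a,b\ge0,\quad a+b\ge1.
\end{align}
Exponents on the operations denote iteration. The degree $d_{a,b}$ of $x_{a,b}$ satisfies
\begin{align}\label{degrees}
d_{a,b}+1=2^a(2^{b+1}-1),\qquad2^{a+b-1}\le d_{a,b}\le2^{a+b+1}.
\end{align}
These degrees are pairwise distinct. Grouping the generators by $\ell=a+b$ shows that this algebra is triangular.

Let $s$ denote any map induced by $BG\subset BSp$. Bott periodicity identifies $\Omega^4BSp$ with $\bZ\times BO$ as an infinite loop space, and we choose the sign so that $s_*[1]=[1]$. We have $H_*(BO)=\bF_2[e_1,e_2,\ldots]$, where $e_n$ comes from $H_n(\mathbb{RP}^\infty)$. The operations satisfy $Q_i[1]=e_i*[2]$ and
\begin{align}\label{kochman}
Q_ie_n\equiv\binom{n+i-1}{n}e_{2n+i}\quad\text{modulo decomposables}
\end{align}
for $i,n\ge1$ \cite{Koc,Pri}.

\begin{lemma}\label{indecomposable}
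Modulo decomposables, $s_*x_{a,b}\equiv e_{d_{a,b}}$.
\end{lemma}
\begin{proof}
The map $s_*$ commutes with products and with $Q_1,Q_2$. By the Cartan formula, the operations preserve decomposables, and $Q_i(x*[n])*[-2n]\equiv Q_ix$ for $x\in H_*(BO)$ of positive degree. By \eqref{kochman}, we have $Q_1e_n\equiv e_{2n+1}$ for all $n$ and $Q_2e_n\equiv e_{2n+2}$ for even $n$. As every $d_{0,b}$ is even, the lemma follows by induction from $Q_i[1]=e_i*[2]$.
\end{proof}

\begin{lemma}\label{betti}
There is a triangular algebra $R^+$ with $\dim H_q(\cB)\le\dim R^+_q$ for all $q$.
\end{lemma}
\begin{proof}
Let $X$ have $n_j$ cells of dimension $j$. Restricting maps from the $j$-skeleton to the $(j-1)$-skeleton gives a fibration with fibre $(\Omega^{j-1}S^3)^{n_j}$. For $j\le3$, the base is simply connected, because $BG$ is $3$-connected. For $j=4$, the base is connected and the fibration is principal. Since $\iota$ is a bijection on components, the monodromy is translation by elements of $\Omega^4_0BG$, which acts trivially on homology. By the Serre spectral sequence, the Betti numbers of $\cB$ are at most those of
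\begin{align}
\Omega^3_0S^3\times(\Omega^2S^3)^{n_3}\times(\Omega S^3)^{n_2}\times(S^3)^{n_1}.
\end{align}
Take $R^+$ to be the homology of this product, with each factor $H_*(S^3)$ replaced by a polynomial algebra on a class of degree $3$.
\end{proof}

\subsection{The energy of a cycle}
\begin{lemma}\label{cheap}
There is $C_2=C_2(X,g,P)$ such that every class in $\iota_*H_q(\Omega^4_\kappa BG)$ comes from $\cB^{<C_2(1+q)}$.
\end{lemma}
\begin{proof}
Fix a connection on the Hopf bundle over $S^4=\mathbb{HP}^1\subset BG$. Fix also a smooth degree one map $\varphi$ from the unit disc $D^4$ to $S^4$ which sends a neighbourhood of $\partial D^4$ to the base point. Let $\cD_w$ be the space of unordered collections of $w$ disjoint round discs in $D^4$. Inserting a translated and rescaled copy of $\varphi$ in each disc gives a map $\bigsqcup_w\cD_w\to\Omega^4BG$ of algebras over the little discs operad.

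Consider a monomial of degree $q$ in the classes $Q_1^aQ_2^b[1]$, with $a+b\ge1$. It comes from $H_q(\cD_w)$, where $w$ is the sum of the numbers $2^{a+b}$ over its factors. By \eqref{degrees}, $w\le2q$. To translate it to the component $\kappa$, shrink the configurations into half of $D^4$ and add $|\kappa-w|$ fixed discs in the other half, carrying $\varphi$ or its reflection. The translated monomials span $H_q(\Omega^4_\kappa BG)$.

Identify $D^4$ with a coordinate disc in $X$ which misses the base point, and pull back the fixed connection by the resulting maps $X\to S^4$. This gives a map $\cD_w\to\cB$ which realizes $\iota_*$ of the translated monomial. Each connection in this family is flat outside at most $4q+|\kappa|$ discs. By scale invariance, all these discs have the same energy in the Euclidean metric, and this metric is uniformly equivalent to $g$ on $D^4$.
\end{proof}

\subsection{Independence of the cycles}
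\begin{proposition}\label{independent}
There is a triangular algebra $R^-$ such that $\iota_*$ has rank at least $\dim R^-_q$ in every degree $q$.
\end{proposition}

If $X$ is spin, its $KO$-orientation extends $s:\Omega^4BG\to\bZ\times BO$ over $\Map(X,BG)$, and $\iota_*$ is injective by Lemma \ref{indecomposable}. In general, we show that the obstruction to such an orientation is carried by a surface and destroys few generators.

\begin{proof}
Write $ko$ and $ku$ for connective real and complex $K$-theory, and $\eta\in\pi_1ko$ for the nonzero element.

\step{1}{The attaching map}
Every closed oriented four-manifold is spin$^c$, hence $ku$-orientable. So the class $[\alpha]\in\widetilde{ko}_3(Y)$ vanishes in $\widetilde{ku}_3(Y)$. Wood's cofibre sequence $\Sigma ko\xrightarrow{\eta}ko\to ku$ (see \cite{BG}) shows that $[\alpha]=\eta\beta$ for some $\beta\in\widetilde{ko}_2(Y)$. Spin bordism and $ko$-homology agree in degree $2$. Hence there are a closed connected spin surface $S$, of genus $h$ say, and a based map $\sigma:S\to Y$ with
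\begin{align}\label{attaching}
[\alpha]=\eta\cdot\sigma_*[S].
\end{align}
Here $[S]\in\widetilde{ko}_2(S)$ is the reduced fundamental class. The collapse $S\to S^2$ sends it to a generator.

\step{2}{A comparison space}
The space $\bZ\times BSp$ is the zeroth space of a $ko$-module spectrum. So, for a connected finite complex $K$ and $j\ge1$, the slant product with $\gamma\in\widetilde{ko}_j(K)$ is an infinite loop map $\gamma^\sharp:\Map(K,BSp)\to\Omega^jBSp$. It is natural in $K$, and it is given by restriction when $\gamma$ is the class of a map $S^j\to K$. Define
\begin{align}
\lambda=\eta\circ[S]^\sharp\circ s:\Map(S,BG)\to\Omega^3BSp.
\end{align}
By \eqref{attaching}, $\lambda\circ\sigma^*$ is based homotopic to $s\circ\alpha^*$, where $\alpha^*:\Map(Y,BG)\to\Omega^3BG$. The homotopy fibre of $\alpha^*$ is $\Map(X,BG)$. Let $\widehat Z$ be the homotopy fibre of $\lambda$. We obtain a map $\Map(X,BG)\to\widehat Z$ whose composite with $\iota$ is homotopic, up to reversing a loop coordinate, to
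\begin{align}\label{composite}
\Omega^4BG\xrightarrow{\ s\ }\Omega^4BSp\longrightarrow\widehat Z.
\end{align}
It is enough to bound the rank of \eqref{composite} from below. The loop space $\Omega^4BSp$ acts on $\widehat Z$ over $\Map(S,BG)$, so this rank is the same on every component. We use the base component $Z\subset\widehat Z$, on which $BO$ acts.

\step{3}{A fibration over a finite complex}
Restriction to the $1$-skeleton of $S$ gives a fibration $\Omega^2BG\to\Map(S,BG)\to G^{2h}$, with simply connected base and fibre. Thus $Z$ fibres over $G^{2h}$, and $BO$ acts fibrewise. The fibre $Z_0$ is the base component of the homotopy fibre of $\eta\circ s:\Omega^2BG\to\Omega^3BSp$. Equivalently, $Z_0$ is the homotopy quotient of $BO$ by $\Omega^2S^3$, acting through the triple loop map
\begin{align}
\psi=\eta\circ s:\Omega^3BG\to\Omega^4_0BSp=BO.
\end{align}
Since $\pi_4BG=\pi_4BSp$ and $\eta:\pi_4BSp\to\pi_5BSp=\bZ/2$ is onto, we have $\psi_*y_1=e_1$. By \eqref{kochman}, $\psi_*y_\ell\equiv e_{2^\ell-1}$ modulo decomposables. Therefore $H_*(BO)$ is free over $H_*(\Omega^2S^3)$, and the bar spectral sequence of the homotopy quotient gives
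\begin{align}
H_*(Z_0)=R:=H_*(BO)/(\psi_*y_1,\psi_*y_2,\ldots).
\end{align}
The algebra $R$ is polynomial on those $e_n$ for which $n+1$ is not a power of $2$.

\step{4}{Only finitely many further relations}
The Serre spectral sequence of $Z\to G^{2h}$ is a spectral sequence of $H_*(BO)$-modules. Its second page is $H_*(G^{2h})\otimes R$, a free $R$-module of finite rank, and it degenerates after finitely many pages. A polynomial algebra over a field is coherent. That is, kernels and cokernels of maps between its finitely presented modules are finitely presented. Hence every page is finitely presented over $R$. In particular, the kernel of the edge map $R\to H_*(Z)$ is a finitely generated proper homogeneous ideal. It is thus contained in the ideal $I$ generated by all elements of degrees $1,\ldots,n_0$, for some $n_0$.

\step{5}{Conclusion}
The algebra $R/I$ is polynomial on those $e_n$ for which $n>n_0$ and $n+1$ is not a power of $2$. Let $R^-\subset H_*(\Omega^4_0BG)$ be generated by the $x_{a,b}$ with $b\ge1$ and $2^{a+b-1}>n_0$. By Lemma \ref{indecomposable} and \eqref{degrees}, their images in $R/I$ are indecomposable and have distinct degrees. They are therefore algebraically independent, and \eqref{composite} is injective on $R^-$. For large $\ell$, exactly $\ell$ of these generators have $a+b=\ell$, so $R^-$ is triangular.
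\end{proof}

\section{Proof of the main result}\label{last}
\subsection{Proof of Theorem \ref{main}(i)}
Let $z$ be a singular $q$-cycle in $\cB^{<E}$ with coefficients in $\Lambda$, where $q>C_0(1+E)$. Its support is compact. We can therefore choose $\delta>0$ so small that $f_\delta<E$ on this support and $2C_1(1+E)\delta\le1$. By Lemmas \ref{complete} and \ref{PS} and Proposition \ref{index}, Lemma \ref{morse} applies to $f_\delta$ with $D=C_0(1+E)$. So $z$ bounds in $\{f_\delta<E\}$, which is contained in $\cB^{<E}$.\qed

\subsection{Proof of Theorem \ref{main}(ii)}
Part (i) and Lemma \ref{betti} bound $N(E)$ from above, while Lemma \ref{cheap} and Proposition \ref{independent} bound it from below:
\begin{align}
\sum_{q\le E/C_2-1}\dim R^-_q\ \le\ N(E)\ \le\sum_{q\le C_0(1+E)}\dim R^+_q.
\end{align}
Apply Lemma \ref{count} to both sides. Replacing $T$ by $T+O(1)$ changes $\frac16T^3-T^2\log_2T$ by $O(T^2)$, so we obtain \eqref{weyl}. This formula can be rewritten as
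\begin{align}
(6\log_2N(E))^{1/3}=T-2\log_2T+O(1).
\end{align}
In particular, $\omega_k$ is finite and tends to infinity. For large $k$, we have $N(\omega_k/2)<k\le N(2\omega_k)$, and hence
\begin{align}
\log_2\omega_k=(6\log_2k)^{1/3}+\tfrac23\log_2\log_2k+O(1).
\end{align}
This is \eqref{values}.\qed

\appendix
\section{Proofs of the estimates}\label{app-est}
We use Uhlenbeck's theorem \cite[Theorem 1.3]{Uhl} with $p=2$ and $p=3$. It states that a $W^{1,p}$ connection on the Euclidean unit four-ball with sufficiently small $\|F\|_{L^2}$ is equivalent, by a $W^{2,p}$ gauge transformation, to $d+\tau$ with $d^*\tau=0$ and $\|\tau\|_{W^{1,p}}\le C\|F\|_{L^p}$. For $p=2$, this gives the scale invariant bound $\|\tau\|_{L^4}\le C\|F\|_{L^2}$.

\subsection{Absorbing the curvature (proof of Lemma \ref{absorb})}
We follow the covering argument of Rozenblum \cite{Roz}. Choose $r_0>0$ so that normal coordinates are $2$-bi-Lipschitz on balls of radius at most $r_0$, and so that Besicovitch's covering theorem \cite[2.8.9, 2.8.14]{Fed} holds for such balls. Let $\mu$ be the measure $(1+|F_A|)^2\,\mathrm{dvol}$, and let $\varepsilon>0$ be less than the volume of every ball of radius $r_0$.

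Each $x\in X$ has a threshold radius $r(x)\in(0,r_0)$ at which $\mu(B(x,r(x)))=\varepsilon$. From these balls, select a cover $\{B_j\}$ of $X$ with multiplicity at most $C$. The number of selected balls is at most
\begin{align}
C\mu(X)/\varepsilon\le C\varepsilon^{-1}(1+\YM(A)).
\end{align}
For small $\varepsilon$, normal coordinates and Uhlenbeck's gauge trivialize $T^*X\otimes\operatorname{ad}P$ over $B_j$, and $\nabla_A=\partial+\Gamma$ with $\|\Gamma\|_{L^4(B_j)}\le C\varepsilon^{1/4}$. Here the Christoffel symbols are estimated using $\operatorname{vol}(B_j)\le\varepsilon$.

Let $W$ consist of the forms whose components in these trivializations have mean zero on every $B_j$. This imposes $4\dim G$ continuous linear conditions per ball. For $a\in W$, the scale invariant Sobolev--Poincar\'e inequality gives
\begin{align}
\|a\|_{L^4(B_j)}\le C\|\partial a\|_{L^2(B_j)}
\le C\|\nabla_Aa\|_{L^2(B_j)}+C\varepsilon^{1/4}\|a\|_{L^4(B_j)}.
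\end{align}
The last term is absorbed if $\varepsilon$ is small. By H\"older's inequality and the bounded multiplicity,
\begin{align}
\int_X(1+|F_A|)|a|^2\le\sum_j\varepsilon^{1/2}\|a\|_{L^4(B_j)}^2\le C\varepsilon^{1/2}\|\nabla_Aa\|^2.
\end{align}
It remains to choose $\varepsilon$ with $C\varepsilon^{1/2}\le\theta$.\qed

\subsection{Elliptic estimate (proof of Lemma \ref{elliptic})}
Put $M=1+\|F_A\|_{L^4}$. Commuting derivatives and integrating by parts gives
\begin{align}
\|\nabla_A^2a\|^2\le\|\nabla_A^*\nabla_Aa\|^2+C\int_X(1+|F_A|)\big(|\nabla_Aa|^2+|a||\nabla_A^2a|\big),
\end{align}
first for smooth $A,a$ and then for all of them by density. By H\"older's inequality and \eqref{sobolev}, the integral is at most $CM\|a\|_{1,A}\|a\|_{2,A}$. If $d_A^*a=0$, the Weitzenb\"ock formula gives
\begin{align}
\|\nabla_A^*\nabla_Aa\|\le C\|\nabla_Ad_Aa\|+CM\|a\|_{1,A}\le C\|L_Aa\|+CM\|a\|_{1,A}.
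\end{align}
The lemma follows from Young's inequality.\qed

\subsection{Weak compactness (proof of Lemma \ref{weak})}
This is Uhlenbeck's compactness theorem with one more derivative. By \eqref{FL4}, the curvatures are bounded in $L^4$. So there is a fixed finite cover by coordinate balls, whose concentric half-size balls still cover $X$, on which the connections have Coulomb gauges $d+\tau_i$ with $\tau_i$ bounded in $W^{1,3}\subset L^{12}$.

In these gauges, $|\partial F_i|\le|\Phi(A_i)|+C(1+|\tau_i|)|F_i|$ is bounded in $L^2$, and $[\tau_i\wedge\tau_i]$ is bounded in $W^{1,2}$. The elliptic system
\begin{align}
d\tau_i=F_i-\tfrac12[\tau_i\wedge\tau_i],\qquad d^*\tau_i=0
\end{align}
then bounds $\tau_i$ in $W^{2,2}$ on smaller balls.

A gauge transformation $u$ relating two $W^{2,2}$ connection forms $\tau,\tau'$ satisfies $du=u\tau-\tau'u$. It therefore lies in $W^{3,2}$, with a bound in terms of their norms. Thus the local gauges are of class $W^{3,2}$, and the transition functions are bounded in $W^{3,2}$. Along a subsequence, the transition functions converge uniformly. The patching construction of \cite[\S3]{Uhl} (see also \cite[\S4.4.2]{DK}) now gives the required global gauge transformations. It uses only products, fixed cutoff functions, and the exponential map and its local inverse, so it preserves bounds in $W^{3,2}$.\qed

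\section{Index and homology}
The following is a standard consequence of \cite{Pal,MP}; compare \cite{LS}.

\begin{lemma}\label{morse}
Let $f$ be a smooth function on a complete separable Riemannian Hilbert manifold, bounded below and satisfying the Palais--Smale condition. Suppose that at each critical point with $f\le E$, the Hessian is coercive on a closed subspace of codimension at most $D$. Then $H_q(\{f<E\};\Lambda)=0$ for all $q>D$ and all $\Lambda$.
\end{lemma}
\begin{proof}
A given cycle lies in $\{f\le E-3\epsilon\}$ for some $\epsilon>0$. The set $K$ of critical points in $\{f\le E\}$ is compact. The Hessian at each of them is Fredholm, being a finite rank perturbation of a coercive operator.

We apply the Marino--Prodi perturbation. Choose finitely many smooth functions $h_j$, bounded together with their gradients, whose differentials span the dual of the kernel of the Hessian at every point of $K$. Put $\tilde f=f+\sum t_jh_j$ with $t$ small, so that $|\tilde f-f|<\epsilon$. On $\{f\le E\}$, the gradient of $\tilde f$ is bounded away from zero outside a small neighbourhood of $K$. Near $K$, it is a small $C^1$ perturbation of a Fredholm map, and hence is proper on fixed small closed balls. So $\tilde f$ satisfies the Palais--Smale condition on $\{f\le E\}$. By the Sard--Smale theorem, its critical points there are nondegenerate for generic $t$. Their indices are at most $D$, as coercivity is an open condition.

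Take a regular value $c\in(E-2\epsilon,E-\epsilon)$ of $\tilde f$. By \cite{Pal}, the set $\{\tilde f\le c\}$ is homotopy equivalent to a finite CW complex of dimension at most $D$. It contains the cycle and is contained in $\{f<E\}$.
\end{proof}

\section{Counting monomials}
\begin{lemma}\label{count}
Let $M(q)$ be the number of monomials of degree at most $q$ in a triangular algebra, and put $T=\log_2q$. Then
\begin{align}
\log_2M(q)=\tfrac16T^3-T^2\log_2T+O(T^2)\quad\text{as }q\to\infty.
\end{align}
\end{lemma}
\begin{proof}
Put $L=\lfloor T-\log_2T\rfloor$. Only $O(T\log T)$ generators in the groups $\ell>L$ have degree at most $q$, and each of them can occur with exponent at most $O(T)$. Discarding these groups changes $\log_2M(q)$ by $O(T\log^2T)$.

Let $d_1,\ldots,d_m$ be the degrees of the remaining generators. Then $m=\frac12T^2+O(T\log T)$ and $\sum d_i=O(L2^L)=O(q)$. Comparing lattice points in a simplex with its volume, we see that the number of monomials of degree at most $q$ in these generators lies between
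\begin{align}
\frac{q^m}{m!\prod d_i}\quad\text{and}\quad\frac{(q+\sum d_i)^m}{m!\prod d_i}.
\end{align}
The logarithms of these two bounds differ by $O(T^2)$. Finally,
\begin{align}
\log_2\frac{q^m}{\prod d_i}=\sum_{\ell\le L}(\ell+O(1))(T-\ell+O(1))=\tfrac16T^3+O(T^2),
\end{align}
and Stirling's formula gives $\log_2m!=T^2\log_2T+O(T^2)$.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{LMN18}
\bibitem[AJ78]{AJ} M.~F. Atiyah and J.~D.~S. Jones, \emph{Topological aspects of Yang--Mills theory}, Comm. Math. Phys. \textbf{61} (1978), 97--118.
\bibitem[BG10]{BG} R.~R. Bruner and J.~P.~C. Greenlees, \emph{Connective real $K$-theory of finite groups}, Math. Surveys Monogr., vol.~169, Amer. Math. Soc., 2010.
\bibitem[BM88]{BM} C.~P. Boyer and B.~M. Mann, \emph{Homology operations on instantons}, J. Differential Geom. \textbf{28} (1988), 423--465.
\bibitem[CLM76]{CLM} F.~R. Cohen, T.~J. Lada, and J.~P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math., vol.~533, Springer, 1976.
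\bibitem[DK90]{DK} S.~K. Donaldson and P.~B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.
\bibitem[Fed69]{Fed} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem[GG19]{GG} P.~Gaspar and M.~A.~M. Guaraco, \emph{The Weyl law for the phase transition spectrum and density of limit interfaces}, Geom. Funct. Anal. \textbf{29} (2019), 382--410.
\bibitem[GKS20]{GKS} M.~J. Gursky, C.~L. Kelleher, and J.~Streets, \emph{Index-energy estimates for Yang--Mills connections and Einstein metrics}, Comm. Math. Phys. \textbf{376} (2020), 117--143.
\bibitem[Gro78]{Gro78} M.~Gromov, \emph{Homotopical effects of dilatation}, J. Differential Geom. \textbf{13} (1978), 303--310.
\bibitem[Gro88]{Gro88} M.~Gromov, \emph{Dimension, non-linear spectra and width}, Geometric aspects of functional analysis, Lecture Notes in Math., vol.~1317, Springer, 1988, pp.~132--184.
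\bibitem[Gut09]{Guth} L.~Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. \textbf{18} (2009), 1917--1987.
\bibitem[Koc73]{Koc} S.~O. Kochman, \emph{Homology of the classical groups over the Dyer--Lashof algebra}, Trans. Amer. Math. Soc. \textbf{185} (1973), 83--136.
\bibitem[LMN18]{LMN} Y.~Liokumovich, F.~C. Marques, and A.~Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. (2) \textbf{187} (2018), 933--961.
\bibitem[LS88]{LS} A.~C. Lazer and S.~Solimini, \emph{Nontrivial solutions of operator equations and Morse indices of critical points of min-max type}, Nonlinear Anal. \textbf{12} (1988), 761--775.
\bibitem[Mas91]{Mas} G.~Masbaum, \emph{On the cohomology of the classifying space of the gauge group over some $4$-complexes}, Bull. Soc. Math. France \textbf{119} (1991), 1--31.
\bibitem[MP75]{MP} A.~Marino and G.~Prodi, \emph{Metodi perturbativi nella teoria di Morse}, Boll. Un. Mat. Ital. (4) \textbf{11} (1975), suppl., 1--32.
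\bibitem[Pal63]{Pal} R.~S. Palais, \emph{Morse theory on Hilbert manifolds}, Topology \textbf{2} (1963), 299--340.
\bibitem[Pri75]{Pri} S.~Priddy, \emph{Dyer--Lashof operations for the classifying spaces of certain matrix groups}, Quart. J. Math. Oxford (2) \textbf{26} (1975), 179--193.
\bibitem[Roz72]{Roz} G.~V. Rozenblum, \emph{Distribution of the discrete spectrum of singular differential operators}, Dokl. Akad. Nauk SSSR \textbf{202} (1972), 1012--1015.
\bibitem[SU81]{SU} J.~Sacks and K.~Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. (2) \textbf{113} (1981), 1--24.
\bibitem[Tau88]{Tau88} C.~H. Taubes, \emph{A framework for Morse theory for the Yang--Mills functional}, Invent. Math. \textbf{94} (1988), 327--402.
\bibitem[Tau89]{Tau89} C.~H. Taubes, \emph{The stable topology of self-dual moduli spaces}, J. Differential Geom. \textbf{29} (1989), 163--230.
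\bibitem[Uhl82]{Uhl} K.~K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.
\end{thebibliography}
\end{document}
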